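\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\bA}{\boldsymbol{A}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\Emax}{E_{\mathrm{max}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Large Average Subtensors of Every Order:\\ Exact Ground-State and Gaussian Fluctuations}
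\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M^*$ be the largest average of a $k\times\cdots\times k$ subtensor of an order-$p$ Gaussian tensor with side $N$. Hegade and K{\i}z{\i}lda\u{g} showed that, for large $p$, $M^*$ is within a factor $1-\epsilon$ of the first moment value $\Emax$. We determine the limit law of $M^*$ in the linear regime $k/N\to\alpha\in(0,1)$ for every $p\ge2$. This includes the submatrix case, raised by Bhamidi, Dey, and Nobel. The rescaled value $k^{(p-1)/2}M^*$ converges to a one-species Parisi formula, and $k^{p/2}(M^*-\E M^*)$ converges to a nondegenerate normal law with an explicit variance. We also find the leading order of $M^*$ uniformly over $p\ge2$ and $1\le k<N$. In particular, $M^*/\Emax\to1$ if and only if $(k/N)^p\to0$.

The model is a non-convex spin glass, so the two-replica bounds behind earlier central limit theorems are not available. Our main tool is an interpolation with exponentially distributed variances, which controls exponential moments of both signs.
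\end{abstract}

\tableofcontents

\section{Introduction}
Let $\bA\in(\R^N)^{\otimes p}$ have i.i.d.\ $\cN(0,1)$ entries. The \emph{large average subtensor problem}, introduced in \cite{HK} and \cite{Erba25}, concerns the \emph{ground-state value}
\[
M^*:=\max_{\substack{I_1,\dots,I_p\subset[N]\\|I_1|=\cdots=|I_p|=k}}\frac1{k^p}\sum_{i_1\in I_1,\dots,i_p\in I_p}A_{i_1,\dots,i_p}.
\]
A union bound shows that, with high probability (w.h.p.), $M^*$ is at most
\[
\Emax:=\sqrt{\frac{2p}{k^p}\log\binom Nk}.
\]
Hegade and K{\i}z{\i}lda\u{g} \cite[Theorem 3.1]{HK} proved that if $\limsup k/N<1$ and $\epsilon>0$, then $M^*\ge(1-\epsilon)\Emax$ w.h.p.\ for all sufficiently large $p$. They left open the case of fixed $p$. For matrices, the regime $k=\alpha N$ had already been posed as a problem in \cite[Section 2.7.1]{BDN}. This leads to the following question.
\begin{center}
\emph{For fixed $p$ and $k\sim\alpha N$, where does $M^*$ lie, and what is its limit law?}
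\end{center}
We answer both parts for all $p\ge2$ and all $\alpha\in(0,1)$.

\subsection{Connections to Non-Convex Spin Glasses}
Let $\Sigma$ be the set of vectors in $\{0,1\}^N$ with exactly $k$ ones. For $\bs=(\sigma_1,\dots,\sigma_p)\in\Sigma^p$, put $x_s=\sigma_s/\sqrt k$ and
\[
H(\bs):=\sqrt k\,\ip{\bA}{x_1\otimes\cdots\otimes x_p},\qquad G:=\max_{\bs\in\Sigma^p}H(\bs)=k^{\frac{p+1}2}M^*.
\]
Then $\E H(\bs)H(\bs')=kR_1\cdots R_p$, where $R_s=\ip{x_s}{x_s'}\in[0,1]$. Thus $H$ is a spin glass with $p$ species and fixed magnetizations. Its covariance is not a convex function of $(R_1,\dots,R_p)$, so the error term in Guerra's interpolation \cite{Guerra} has no sign. This difficulty disappears for \emph{principal} subtensors, those with $I_1=\cdots=I_p$. We write $M^*_{\mathrm{pr}}$ for their largest average.

\subsection{Prior Work}
For $p=2$ and $k=O(\log N/\log\log N)$, Bhamidi, Dey, and Nobel \cite{BDN} proved a Gumbel limit law. Algorithms for sublinear $k$ are studied in \cite{GL,HK,BGG}. In the linear regime, \cite{Erba24,Erba25} give replica predictions, and Stojnic \cite{Stojnic} gives upper bounds for $p=2$. Gamarnik, Jagannath, and Sen \cite{GJS} found the leading order for principal submatrices.

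The leading order of non-convex spin glasses has recently become accessible. Mourrat \cite{Mourrat} proved a one-sided bound, and Bates and Sohn \cite{BS} bounded balanced models from below by one-species models. Chen, Issa, and Mourrat \cite{CIM} identified the free energy for centered Ising spins and reduced balanced models to one species; see also \cite{Ho}. Boursier and Mourrat \cite{BM} treated Ising spins with fixed magnetizations, and \cite{CHI} concerns vector spins.

For one-species even Ising models with an external field, central limit theorems were proved in \cite{CDP} for the free energy and in \cite{CHL} for the ground-state. These proofs combine Stein's method with disorder chaos. The latter comes from a two-replica bound that needs convexity.

\section{Overview of Our Results}
\paragraph{The Linear Regime.} Our main result is the following.
\begin{theorem}[Informal, see Theorems \ref{thm:value} and \ref{thm:clt}]
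For every $p\ge2$ and $k/N\to\alpha\in(0,1)$, there are explicit constants $\sP_p(\alpha),\sV_p(\alpha)>0$ such that
\[
k^{\frac{p-1}2}M^*\to\sP_p(\alpha)\quad\text{in probability},\qquad k^{\frac p2}\bigl(M^*-\E M^*\bigr)\Rightarrow\cN\bigl(0,\sV_p(\alpha)\bigr).
\]
\end{theorem}
So the Gumbel law of \cite{BDN} is replaced by a normal law at every positive density.

\paragraph{All Orders and Sizes.} We also determine exactly when the first moment value is correct.
\begin{theorem}[Informal, see Theorem \ref{thm:all}]
Let $p\ge2$ and $1\le k<N$ depend on $N$ arbitrarily. Then $\E M^*\sim\varrho_p(k/N)\Emax$ for an explicit function $\varrho_p$. Moreover, $M^*/\Emax\to1$ in probability if and only if $(k/N)^p\to0$.
\end{theorem}

\paragraph{Comparison with \cite{BM}.} In terms of $\pm1$ spins with overlap $\tilde R_s$, we have $R_s=(4\alpha-1+\tilde R_s)/(4\alpha)$ when $k=\alpha N$. For $\alpha\ge1/4$ the covariance therefore has nonnegative coefficients, and \cite[Theorem 1.2]{BM} yields the leading order of $M^*$ as a limit of min-max formulas. Theorem \ref{thm:value} covers all $\alpha$ and has a one-species form, but it should be regarded as close to \cite{BM,CIM}. Our main contribution is the limit law, Theorem \ref{thm:clt}, together with the interpolation that proves it. We know of no earlier central limit theorem for the ground-state of a non-convex mean-field spin glass with discrete spins.

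\paragraph{Notation.} We write $x_+=\max(x,0)$, $|\cdot|$ for the Euclidean norm, $\boldsymbol 1$ for the all-ones vector, and $\preceq$ for the positive semidefinite order. The letter $g$ denotes a standard normal variable or vector. A prime on a function of $(t,x)$ is a derivative in $x$.

\section{Ground-State Value and Fluctuations}
For $a\ne0$ and $\tau\ge0$, let
\[
\cT_{a,\tau}f(x):=\frac1a\log\E\exp\Bigl(af\bigl(x+\sqrt\tau g-\tfrac12a\tau\bigr)\Bigr),\qquad \cT_{0,\tau}f(x):=\E f(x+\sqrt\tau g).
\]
For a step function $\zeta:[0,1)\to\R$, set $f_\zeta(1,x)=x_+$, and $f_\zeta(t,\cdot)=\cT_{a,t'-t}f_\zeta(t',\cdot)$ whenever $\zeta=a$ on $[t,t')$. Then $f_\zeta$ solves the Parisi equation in the form
\begin{equation}\label{eq:pde}
\partial_tf+\tfrac12f''=\tfrac12\zeta(t)f'(1-f').
\end{equation}
Let $\mathcal U$ be the set of nondecreasing right-continuous functions $\zeta:[0,1)\to[0,\infty)$. By Lemma \ref{lem:exist}, the definition of $f_\zeta$ extends to $\mathcal U$ by continuity, and the minimum below is attained. Define
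\[
\cP(\zeta,h):=\frac{f_\zeta(0,h)}\alpha-h+\frac12\int_0^1\zeta(t)\bigl(1-t^{\frac1{p-1}}\bigr)dt,\qquad
\sP_p(\alpha):=p\min_{\zeta\in\mathcal U,\,h\in\R}\cP(\zeta,h).
\]
This is a fixed-magnetization version of the zero-temperature functional of Auffinger and Chen \cite{AC}.

\begin{theorem}\label{thm:value}
Fix $p\ge2$ and let $k/N\to\alpha\in(0,1)$. Then $k^{(p-1)/2}M^*$ and $\sqrt p\,k^{(p-1)/2}M^*_{\mathrm{pr}}$ both converge to $\sP_p(\alpha)$ in $L^2$.
\end{theorem}

Let $(\zeta_*,h_*)$ be any minimizer of $\cP$, and let $t_*$ be the length of the interval $\{\zeta_*=0\}$. Define
\[
\sV_p(\alpha):=\frac p\alpha\Var\Bigl(f_{\zeta_*}\bigl(t_*,h_*+\sqrt{t_*}\,g\bigr)\Bigr)-(p-1)\,t_*^{\frac p{p-1}}.
\]

\begin{theorem}\label{thm:clt}
Fix $p\ge2$, let $k/N\to\alpha\in(0,1)$, and put $Z_N=k^{p/2}(M^*-\E M^*)$. Then $\alpha^p\le\sV_p(\alpha)\le1$, and for every real sequence $y_N=o(\sqrt N)$,
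\begin{equation}\label{eq:mgf}
\log\E e^{y_NZ_N}=\bigl(\tfrac12\sV_p(\alpha)+o(1)\bigr)y_N^2.
\end{equation}
Consequently, $Z_N\Rightarrow\cN(0,\sV_p(\alpha))$ with convergence of all moments, and
\[
\log\mathbb P[\pm Z_N\ge y_N]\sim-\frac{y_N^2}{2\sV_p(\alpha)}\qquad\text{whenever }1\ll y_N\ll\sqrt N.
\]
\end{theorem}
In particular, $\sV_p(\alpha)$ does not depend on the choice of minimizer. For the last result, let $\bar A$ be the average of all entries of $\bA$, and put
\[
\varrho_p(\alpha):=\sP_p(\alpha)\sqrt{\frac{\alpha}{2p\,\mathsf H(\alpha)}},\qquad \mathsf H(\alpha):=-\alpha\log\alpha-(1-\alpha)\log(1-\alpha).
\]

\begin{theorem}\label{thm:all}
Let $N\to\infty$, with arbitrary $p=p_N\ge2$ and $1\le k=k_N<N$. Then
\[
\frac{M^*-\bar A}{\varrho_p(k/N)\Emax}\to1\quad\text{in }L^2.
\]
We always have $\varrho_p(\alpha)\le\sqrt{1-\alpha^p}$, and the ratio of the two sides tends to $1$ whenever $p\to\infty$ or $\alpha(1-\alpha)\to0$. Finally, $M^*/\Emax\to1$ in probability if and only if $(k/N)^p\to0$.
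\end{theorem}

\subsection{Proof Overview for Theorem \ref{thm:clt}}
\paragraph{Exponential Moments.} Let
\[
\Lambda_N(\lambda):=\frac1{k\lambda}\log\E e^{\lambda G},\qquad\Lambda_N(0):=\frac{\E G}k.
\]
This function is convex, by a theorem of W.-K. Chen. Suppose we have a lower bound at $\lambda=0$, and an upper bound near $0$ that touches it and is differentiable there. Then the slope of $\Lambda_N$ near $0$ is determined, which is \eqref{eq:mgf}. The lower bound follows by comparison with principal subtensors. The work lies in the upper bound, especially for $\lambda<0$.

\paragraph{Random Variances.} We use a hierarchical interpolation whose first exponent is $\lambda$, as in \cite{Guerra,Talagrand}. The new feature is that the Gaussian fields at later levels have exponentially distributed variances. Each step of the recursion is then a resolvent, so it satisfies a pointwise differential inequality. As a result, conditionally on any history, the tail sums of the overlaps dominate those of a reference sequence. A rearrangement inequality then takes the place of convexity. No Ghirlanda--Guerra identities are needed, which matters because the disorder is tilted by $e^{\lambda G}$.

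\paragraph{Negative $\lambda$.} Two further issues arise when $\lambda<0$. First, the overlap at the first level need not concentrate. We bound it by the overlaps at later levels, at a cost $o(|\lambda|)$. Second, the end of the interpolation involves an optimization over the variances inside a negative moment. We take it outside by a saddle point argument.

\section{Open Questions and Future Work}
Theorem \ref{thm:clt} is centered at the mean. We do not prove that $\E M^*$ can be replaced by $k^{-(p-1)/2}\sP_p(k/N)$, since this needs a rate in Theorem \ref{thm:value}. Our lower bound uses the symmetry between the $p$ modes, and we do not treat rectangular subtensors. It would also be interesting to find the fluctuations for non-Gaussian entries, where Theorem \ref{thm:chen} below is unavailable.

\section{Proofs}
Until Section \ref{sec:all}, $p\ge2$ is fixed and $k/N\to\alpha\in(0,1)$. We write $\sP=\sP_p(\alpha)$, $\sV=\sV_p(\alpha)$, and
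\[
\ell_\beta(x):=\frac1\beta\log(1+e^{\beta x}),\qquad
\chi(q):=\int_q^1\bigl(1-t^{\frac1{p-1}}\bigr)dt=\frac1p-q+\frac{p-1}pq^{\frac p{p-1}}\ge0.
\]
The function $\ell_\beta$ decreases in $\beta>0$, and $0\le\ell_\beta(x)-x_+\le(\log2)/\beta$. The operator $\cT_{a,\tau}$ preserves order, commutes with translations and with adding constants, and fixes the functions $0$ and $x$. For $a>0$ it also fixes $\ell_a$.

\subsection{Proof of Theorems \ref{thm:value} and \ref{thm:clt}}
\begin{lemma}\label{lem:exist}
The map $\zeta\mapsto f_\zeta$ extends to $\mathcal U$, continuously from $L^1_{\mathrm{loc}}([0,1))$ to the uniform distance. The minimum of $\cP$ is attained, and $\sP_p$ is positive and continuous on $(0,1)$.
\end{lemma}
\begin{proof}
Take step functions $\zeta,\tilde\zeta$. We have $0\le f_\zeta'\le1$. Apply the maximum principle to \eqref{eq:pde} with terminal condition $\ell_\beta$, and let $\beta\to\infty$. This shows that $f_\zeta$ is nonincreasing in $\zeta$ and that, for $t\le t'\le 1$,
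\begin{equation}\label{eq:lip}
\|f_\zeta(t,\cdot)-f_{\tilde\zeta}(t,\cdot)\|_\infty\le\|f_\zeta(t',\cdot)-f_{\tilde\zeta}(t',\cdot)\|_\infty+\frac18\int_t^{t'}|\zeta-\tilde\zeta|.
\end{equation}
For $\zeta\ge0$ we get $x_+\le f_\zeta(t,x)\le f_0(t,x)\le x_++\sqrt{1-t}$. Taking $t'$ close to $1$ in \eqref{eq:lip} gives the extension, and these bounds pass to the limit.

For every $t<1$, we have $\cP(\zeta,h)\ge(h_+/\alpha-h)+\frac12\zeta(t)\chi(t)$. So along a minimizing sequence $h$ is bounded and $\zeta$ is locally bounded. Helly's theorem and Fatou's lemma give a minimizer. The minimum is positive, since the integral in $\cP$ is positive if $\zeta\ne0$, and $\E(h+g)_+/\alpha>h$. Finally, $\alpha\sP_p(\alpha)$ is an infimum of affine functions of $\alpha$, hence concave and continuous.
\end{proof}

The two theorems follow from the next two propositions, proved in Sections \ref{sec:upper} and \ref{sec:lower}.

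\begin{proposition}\label{prop:upper}
Let $\lambda\ne0$, $\gamma>|\lambda|$ and $t_0\in[0,1]$. Let $\zeta$ be a nondecreasing step function with $\zeta=\lambda$ on $[0,t_0)$ and $\zeta\ge\gamma$ on $[t_0,1)$. Then, for every $h\in\R$,
\[
\limsup_{N\to\infty}\Lambda_N(\lambda)\le p\,\cP(\zeta,h)+\frac{p\lambda^2}{2\gamma}.
\]
\end{proposition}

\begin{proposition}\label{prop:lower}
We have $\E M^*\ge\sqrt p\,\E M^*_{\mathrm{pr}}$ and $\liminf\sqrt p\,k^{(p-1)/2}\E M^*_{\mathrm{pr}}\ge\sP$.
\end{proposition}

We also use the following result.
\begin{theorem}[{\cite[Theorem 1]{Chen}}]\label{thm:chen}
Let $F:\R^n\to\R$ be convex, with $\E e^{\lambda F(g)}<\infty$ for all $\lambda>0$. Then $\lambda\mapsto\lambda^{-1}\log\E e^{\lambda F(g)}$, extended by $\E F(g)$ at $0$, is convex on $\R$.
\end{theorem}

\paragraph{Expansion at $\lambda=0$.} Fix $B>1$. Let $\zeta_\lambda$ equal $\lambda$ on $[0,t_*)$ and $\max(\zeta_*,B|\lambda|)$ on $[t_*,1)$. Approximating $\zeta_\lambda$ from below by step functions on $[t_*,1)$, we see that Proposition \ref{prop:upper} applies to it with $\gamma=B|\lambda|$. Since $\zeta_*>0$ on $(t_*,1)$,
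\[
\int_{t_*}^1|\zeta_\lambda-\zeta_*|=\int_{t_*}^1(B|\lambda|-\zeta_*)_+=o(|\lambda|)\qquad\text{as }\lambda\to0.
\]
Put $Q=f_{\zeta_*}(t_*,h_*+\sqrt{t_*}g)$ and $h_\lambda=h_*+\lambda t_*/2$. By \eqref{eq:lip},
\[
f_{\zeta_\lambda}(0,h_\lambda)=\frac1\lambda\log\E e^{\lambda Q}+o(|\lambda|)=f_{\zeta_*}(0,h_*)+\frac\lambda2\Var Q+o(|\lambda|).
\]
The term $-h$ in $\cP$ changes by $-\lambda t_*/2$. The integral term changes by $\frac\lambda2\bigl(t_*-\frac{p-1}pt_*^{p/(p-1)}\bigr)+o(|\lambda|)$. Hence $p\cP(\zeta_\lambda,h_\lambda)=\sP+\lambda\sV/2+o(|\lambda|)$. The error term in Proposition \ref{prop:upper} is $p|\lambda|/(2B)$, and $B$ is arbitrary. Therefore
\begin{equation}\label{eq:touch}
\limsup_{N\to\infty}\Lambda_N(\lambda)\le\sP+\tfrac12\lambda\sV+o(|\lambda|)\qquad\text{as }\lambda\to0\text{ from either side.}
\end{equation}

\paragraph{Conclusion.} By Jensen's inequality, $\Lambda_N(0)\le\Lambda_N(\lambda)$ for $\lambda>0$. So \eqref{eq:touch} and Proposition \ref{prop:lower} show that both means in Theorem \ref{thm:value} tend to $\sP$. Both variances are at most $1/k$ by the Gaussian Poincar\'e inequality. This proves Theorem \ref{thm:value}.

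Since $G$ is a convex Lipschitz function of $\bA$, Theorem \ref{thm:chen} shows that $\Lambda_N$ is convex. Let $0\ne\lambda_N\to0$ and fix $\lambda>0$. For large $N$,
\[
\frac{\Lambda_N(0)-\Lambda_N(-\lambda)}{\lambda}\le\frac{\Lambda_N(\lambda_N)-\Lambda_N(0)}{\lambda_N}\le\frac{\Lambda_N(\lambda)-\Lambda_N(0)}\lambda.
\]
Let $N\to\infty$ and then $\lambda\downarrow0$. By \eqref{eq:touch} and $\Lambda_N(0)\to\sP$, the middle term tends to $\sV/2$. For $\lambda_N=y_N/\sqrt k$, it equals $y_N^{-2}\log\E e^{y_NZ_N}$. This proves \eqref{eq:mgf}. Constant sequences $y_N$ give convergence in law and of moments, and the G\"artner--Ellis theorem gives the tail estimate.

It remains to bound $\sV=\lim\Var Z_N$. The Poincar\'e inequality gives $\Var Z_N\le1$. The variable $M^*-\bar A$ depends only on the entries $A_{i_1,\dots,i_p}-\bar A$, so it is independent of $\bar A$. Thus $\Var Z_N\ge k^p\Var\bar A=(k/N)^p$. \qed

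\subsection{Concavity in the Variances}\label{sec:concave}
Fix real numbers $\zeta_0<\cdots<\zeta_{K+1}=\beta$ with $\beta>0$, and let $w_l=\zeta_{l+1}-\zeta_l$. For $\tau\in[0,\infty)^{K+1}$ and a probability measure $\mu$ on $\R$, put $q_j=\tau_0+\cdots+\tau_j$ and
\[
F_\tau:=\cT_{\zeta_0,\tau_0}\cdots\cT_{\zeta_K,\tau_K}\ell_\beta,\qquad
\phi^\mu(\tau):=\min_h\Bigl\{\frac1\alpha\int F_\tau(x+h)\,\mu(dx)-h\Bigr\},\qquad\phi:=\phi^{\delta_0}.
\]
For nonnegative exponents, the concavity of $\phi$ is due to \cite{BM}, and in the centered case to \cite{CIM,Ho}. We also need negative exponents and log-concave $\mu$, so we give a full proof.

\begin{lemma}\label{lem:concave}
\begin{itemize}
\item[(a)] $F_\tau$ is strictly convex, $\phi$ is $C^1$, and $\partial_{\tau_j}\phi=\frac12\sum_{l=j}^Kw_l(1-r_l)$. Here $\alpha\le r_0\le\cdots\le r_K<1$ depend on $\tau$, and $r_j=r_{j-1}$ if $j\ge1$ and $\tau_j=0$.
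\item[(b)] $\phi$ is concave.
\item[(c)] Suppose $\zeta_0\ge0$ and $\mu=e^{-V}dx$, where $V$ is smooth and $V''$ lies between two positive constants. Then $\phi^\mu$ is $C^1$ and concave.
\end{itemize}
\end{lemma}
\begin{proof}
The function $F_\tau(x)$ is smooth in $(\tau,x)$ up to the boundary. Its derivatives of positive order are bounded, locally uniformly in $\tau$. By continuity, we may assume that $0<q_0<\cdots<q_K$, and we use the $q_j$ as coordinates.

Let $f$ solve \eqref{eq:pde} on $[0,q_K]$, with $\zeta=\zeta_j$ on $[q_{j-1},q_j)$, $q_{-1}=0$ and $f(q_K,\cdot)=\ell_\beta$. Thus $F_\tau=f(0,\cdot)$. Write
\[
u=f',\quad v=f'',\quad f_i=\partial_{q_i}f,\quad f_{ij}=\partial_{q_i}\partial_{q_j}f,\quad \cL=\tfrac12\partial_x^2+\zeta(u-\tfrac12)\partial_x,\quad\cD=\partial_t+\cL.
\]
Differentiating \eqref{eq:pde} gives
\begin{gather*}
\cD u=0,\qquad\cD v=-\zeta v^2,\qquad\cD v'=-3\zeta vv',\\
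\cD f_i=0,\qquad\cD f_i'=-\zeta vf_i',\qquad\cD f_{ij}=-\zeta f_i'f_j',
\end{gather*}
where the second line holds for $t<q_i$ and $i\le j$. The jump of $\partial_tf$ at $q_i$ gives the terminal condition $f_i(q_i-,\cdot)=\frac12w_iu(1-u)$. For $i=K$, this uses that $\ell_\beta$ is a stationary solution when $\zeta=\beta$.

Since $\ell_\beta''>0$ and $|\ell_\beta'''|\le\beta\ell_\beta''$, the Feynman--Kac formula gives $v>0$ and $|v'|\le Cv$. As $f-\ell_\beta$ is bounded, $u$ increases from $0$ to $1$ in $x$. So the minimizing $h$ is unique and smooth in $\tau$. For $\mu=\delta_0$, let $X$ be the diffusion with generator $\cL$ started at this $h$. Then $u(t,X_t)$ is a martingale in $(0,1)$ started at $\alpha$. Hence
\[
\partial_{q_j}\phi=\frac{f_j(0,h)}\alpha=\frac{w_j}2(1-r_j),\qquad r_j:=\frac1\alpha\E\,u(q_j,X_{q_j})^2.
\]
This proves (a).

Next, put $a_i=f_i'/v$ for $t<q_i$. The functions $f_i'$ and $v$ solve the same linear equation, and $a_i(q_i-,\cdot)=\frac12w_i(1-2u)$. So $|a_i|\le w_i/2$ and $\cD a_i+(v'/v)a_i'=0$. This is the backward equation of a one-dimensional diffusion with bounded, locally Lipschitz drift. Its flow preserves order, so \emph{$a_i$ is nonincreasing in $x$}.

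For $i<j$, put $D_{ij}=f_{ij}-a_ia_jv$. At time $q_i-$ we have $f_{ij}=\frac12w_i(1-2u)f_j'$, so $D_{ij}=0$ there. The equations above give $\cD D_{ij}=-va_i'a_j'\le0$. Thus $D_{ij}(t,X_t)$ is a bounded supermartingale ending at $0$, from any starting point. Hence $D_{ij}\ge0$.

We now evaluate all functions at $(0,x+h)$, where $h$ is the minimizer for $\mu$. Let $\bar a_j=\int a_jv\,d\mu/\int v\,d\mu$. Implicit differentiation gives
\[
\alpha\,\partial_{q_i}\partial_{q_j}\phi^\mu=\int f_{ij}\,d\mu-\bar a_j\int f_i'\,d\mu.
\]
For $i<j$, this equals $\int D_{ij}\,d\mu+\int a_i(a_j-\bar a_j)v\,d\mu$. It is nonnegative by Chebyshev's association inequality.

Translation invariance in time gives $\sum_if_i=-\partial_tf$. So $\sum_if_i'=\cL u$ and $\sum_if_{ij}=\cL f_j=\frac12a_j'v+a_j\cL u$. The row sums are therefore
\[
\alpha\sum_i\partial_{q_i}\partial_{q_j}\phi^\mu=\int\Bigl(\tfrac12a_j'v+(a_j-\bar a_j)\cL u\Bigr)d\mu.
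\]
For $\mu=\delta_0$, this is $\frac12a_j'v\le0$. In case (c), integration by parts turns it into
\[
\int(a_j-\bar a_j)\Bigl(\tfrac12V'+\zeta_0(u-\tfrac12)\Bigr)v\,d\mu.
\]
The middle factor is increasing, so this is nonpositive by Chebyshev's inequality. A symmetric matrix $(m_{ij})$ with nonnegative off-diagonal entries and nonpositive row sums is negative semidefinite, because
\[
\sum_{i,j}m_{ij}y_iy_j=\sum_i\Bigl(\sum_jm_{ij}\Bigr)y_i^2-\sum_{i<j}m_{ij}(y_i-y_j)^2.
\]
This proves (b) and (c).
\end{proof}

\subsection{Proof of Proposition \ref{prop:upper}}\label{sec:upper}
\paragraph{Parameters.} Fix $\beta>\max(\gamma,\sup\zeta)$ and small $\delta,\epsilon>0$. We will let $N\to\infty$, $\epsilon\to0$, $\delta\to0$ and $\beta\to\infty$, in this order. Choose levels $\lambda=\zeta_0<\zeta_1<\cdots<\zeta_{K+1}=\beta$ with
\[
\lambda_+<\zeta_1\le\lambda_++\delta,\qquad w_l=\zeta_{l+1}-\zeta_l\le\delta\quad(l\ge1).
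\]
We require that they include all values of $\zeta$, and that $\gamma=\zeta_{J+1}$ for some $J$. For small $\delta$,
\[
W:=\sum_{l=2}^Jw_l=\gamma-\zeta_2>w_0.
\]
Let $\tau_j^*$ be the length of $\{\zeta=\zeta_j\}$. Let $q_l$ and $r_l$ be the quantities of Section \ref{sec:concave} at $\tau^*$. Since $\tau_1^*=\cdots=\tau_J^*=0$, we have $r_0=\cdots=r_J$. Define
\[
c_j:=\sum_{l=j}^Kw_l(1-r_l)=2\partial_{\tau_j}\phi(\tau^*)>0,\qquad b:=r_0^{p-1}\Bigl(1-\frac{w_0}W\Bigr)>0.
\]

\paragraph{The Interpolation.} Fix $\theta\in[0,1]$. For $s\in[p]$ and $0\le j\le K$, let
\[
Y_{s,j}:=\sqrt{T_{s,j}}\,g_{s,j}-\tfrac12\zeta_jT_{s,j}\boldsymbol 1\in\R^N,\qquad Y_j:=(Y_{1,j},\dots,Y_{p,j}).
\]
Here $T_{s,0}=(1-\theta)b$. For $j\ge1$, the variable $T_{s,j}-\epsilon$ is exponential with rate $\kappa_j:=k\zeta_jc_j/2$. The $g_{s,j}$, the $T_{s,j}$ and $\bA$ are all independent. Note that
\begin{equation}\label{eq:one}
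\E e^{\zeta_j\ip{Y_j}{\bs}}=1\qquad\text{for all }\bs\in\Sigma^p.
\end{equation}
For $z\in(\R^N)^p$ and $1\le j\le K$, define
\begin{gather*}
\Phi_K(z):=\frac1\beta\log\sum_{\bs\in\Sigma^p}e^{\beta(\sqrt\theta H(\bs)+\ip z\bs)},\qquad
\Phi_{j-1}(z):=\frac1{\zeta_j}\log\E_{Y_j}e^{\zeta_j\Phi_j(z+Y_j)},\\
\Psi(\theta):=\frac1{k\lambda}\log\E e^{\lambda\Phi_0(Y_0)}.
\end{gather*}
By induction, $\Phi_j(z+y)\le\Phi_j(z)+\max_{\bs}\ip y\bs$. So \eqref{eq:one} shows that these functions are finite and justifies differentiation under the expectations. Induction and \eqref{eq:one} also give $\Phi_j(z)\ge\sqrt\theta H(\bs)+\ip z\bs$ for every $\bs$. Hence, for either sign of $\lambda$,
\begin{equation}\label{eq:start}
\Lambda_N(\lambda)\le\Psi(1).
\end{equation}

Let $\bE$ denote expectation under the following tilted law. First sample $(\bA,Y_0)$ with density proportional to $e^{\lambda\Phi_0(Y_0)}$ relative to its original law. Then, for $j=1,\dots,K$, sample $(T_{s,j},g_{s,j})_s$ with conditional density proportional to $e^{\zeta_j\Phi_j(Y_0+\cdots+Y_j)}$. Finally, sample $\bs$ from the Gibbs measure associated with $\Phi_K(Y_0+\cdots+Y_K)$.

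Let $\cF_j$ be the information available after step $j$, with $\bs$ revealed at step $K+1$. Write $\bE_j$ and $\Cov_j$ for conditional expectation and covariance given $\cF_j$, and let $\bE_{-1}=\bE$. Put
\begin{gather*}
m_{s,l}:=\bE_lx_s,\qquad\rho_{s,l}:=|m_{s,l}|^2,\qquad\Xi_l:=|\bE_l\,x_1\otimes\cdots\otimes x_p|^2,\\
S_{s,j}:=\bE_{j-1}\sum_{l=j}^Kw_l(\rho_{s,l}-r_l).
\end{gather*}
Differentiating the recursion gives, at the point $Y_0+\cdots+Y_j$,
\begin{equation}\label{eq:hess}
\nabla\Phi_j=\bE_j\bs,\qquad\nabla^2\Phi_j=\sum_{l=j+1}^{K+1}\zeta_l\,\bE_j\Cov_{l-1}(\bE_l\bs).
\end{equation}
Let $\nabla_s$ and $\Delta_s$ act on the $s$th block of $z$. Take the trace, sum by parts, and use $\rho_{s,K+1}=1$. For $1\le j\le K$, this gives
\begin{equation}\label{eq:lap}
\Delta_s\Phi_{j-1}+\zeta_j|\nabla_s\Phi_{j-1}|^2-\zeta_jk=k\sum_{l=j}^Kw_l(1-\bE_{j-1}\rho_{s,l})=k(c_j-S_{s,j}).
\end{equation}
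In the same way, $\bE[\Delta_s\Phi_0+\lambda|\nabla_s\Phi_0|^2-\lambda k]=k(c_0-S_{s,0})$. The tensor $\sqrt\theta\bA$ also enters $\Phi_K$ as a linear field, so \eqref{eq:hess} holds for it with $\sqrt k\,x_1\otimes\cdots\otimes x_p$ in place of $\bs$. Gaussian integration by parts now gives
\begin{equation}\label{eq:deriv}
2\Psi'(\theta)=\beta-\sum_{l=0}^Kw_l\bE\Xi_l-b\sum_{s=1}^p(c_0-S_{s,0}).
\end{equation}

\paragraph{Two Consequences of the Random Variances.} Part (a) below is the reason for the exponential variables. Part (b) is a version of the covariance bound in stochastic localization; see \cite{EM}. Put $\eta:=(k\epsilon\zeta_1^2)^{-1/2}$, which tends to $0$ as $N\to\infty$.

\begin{lemma}\label{lem:two}
For $s\in[p]$ and $1\le j\le K$, almost surely,
\[
\text{(a)}\quad S_{s,j}\ge0,\qquad\qquad\text{(b)}\quad\bE_{j-1}\Cov_j(x_s)\preceq\eta^2I.
\]
\end{lemma}
\begin{proof}
(a) Let $U=e^{\zeta_j\Phi_{j-1}}$. For $a>0$, let $P_aU$ be the average of $U$ after adding $\sqrt ag-\frac12\zeta_ja\boldsymbol 1$ to the $s$th block of its argument. This amounts to replacing $T_{s,j}$ by $T_{s,j}+a$ in the definition of $U$. The density of $T_{s,j}+a$ is at most $e^{\kappa_ja}$ times that of $T_{s,j}$, so $P_aU\le e^{\kappa_ja}U$. Differentiate at $a=0$, using $\ip{\boldsymbol 1}{\nabla_s\Phi_{j-1}}=k$ and \eqref{eq:lap}. We get $\frac12\zeta_jk(c_j-S_{s,j})\le\kappa_j$, which is (a).

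(b) Given $\cF_{j-1}$ and $(T_{s,j})_s$, the vector $Y_j$ has a density $e^{-V}$ with Gaussian tails, and $\nabla^2V\preceq\epsilon^{-1}I-\zeta_j\nabla^2\Phi_j$. Integration by parts gives $\int\nabla^2V\,e^{-V}=\int\nabla V\nabla V^{\mathsf T}e^{-V}\succeq0$. Hence $\zeta_j\bE_{j-1}\nabla^2\Phi_j\preceq\epsilon^{-1}I$. Finally, \eqref{eq:hess} gives $\nabla^2\Phi_j\succeq\zeta_1\Cov_j(\bs)$.
\end{proof}

\paragraph{A Rearrangement Inequality.} The next lemma replaces convexity of the covariance.
\begin{lemma}\label{lem:rearr}
Let $(\cG_l)_{l=1}^K$ be a filtration. For each $s\in[p]$, let $(y_{s,l})_{l=1}^K$ be adapted, nondecreasing and $[0,1]$-valued, and let $e_s\ge0$ be integrable. Suppose that
\[
B_{s,j}:=\bE\Bigl[\sum_{l=j}^Kw_l(y_{s,l}-r_l)+e_s\Bigm|\cG_j\Bigr]\ge0\qquad\text{for all }s,j.
\]
Then
\[
\bE\sum_{l=1}^Kw_l\Bigl(\prod_sy_{s,l}-r_l^p\Bigr)\ge r_1^{p-1}\sum_s\bE\sum_{l=1}^Kw_l(y_{s,l}-r_l)-\sum_s\bE e_s.
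\]
\end{lemma}
\begin{proof}
Fix $s$ and omit it from the notation. Let $B_{K+1}=e$ and $\Theta_1=1$. Put $\Theta_{j+1}=\Theta_j$ if $y_j\ge r_j$, and otherwise
\[
\Theta_{j+1}=\Theta_j\frac{B_j}{B_j+w_j(r_j-y_j)}.
\]
Define $\tilde y_j=r_j+\Theta_j(y_j-r_j)_+\in[r_j,1]$. This sequence is adapted. It is also nondecreasing. Indeed, if $y_j<r_j$, then $\tilde y_j=r_j\le\tilde y_{j+1}$. Otherwise, $\tilde y_{j+1}\ge(1-\Theta_j)r_{j+1}+\Theta_jy_{j+1}\ge\tilde y_j$.

Since $\bE[B_{j+1}\mid\cG_j]=B_j-w_j(y_j-r_j)$, in both cases we have
\[
\Theta_jB_j=w_j(\tilde y_j-r_j)+\bE[\Theta_{j+1}B_{j+1}\mid\cG_j].
\]
Iterating and subtracting from the definition of $B_j$ gives
\begin{equation}\label{eq:major}
\bE\Bigl[\sum_{l=j}^Kw_l(y_l-\tilde y_l)+(1-\Theta_{K+1})e\Bigm|\cG_j\Bigr]=(1-\Theta_j)B_j\ge0.
\end{equation}
For $j=1$ the right side vanishes, so $\bE\sum_lw_l\tilde y_l\ge\bE\sum_lw_ly_l$.

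Let $(a_l)$ be any adapted nondecreasing sequence in $[0,1]$, with $a_0=0$. Multiply \eqref{eq:major} by $a_j-a_{j-1}$, sum over $j$, and take expectations. This gives $\bE\sum_lw_la_l(y_l-\tilde y_l)\ge-\bE e$. We use this to replace $y_s$ by $\tilde y_s$ one factor at a time, with $a_l$ the product of the other factors. The total loss is at most $\sum_s\bE e_s$. Finally, $\tilde y_{s,l}\ge r_l\ge r_1$ gives $\prod_s\tilde y_{s,l}-r_l^p\ge r_1^{p-1}\sum_s(\tilde y_{s,l}-r_l)$.
\end{proof}

\paragraph{Controlling the Levels $l\ge1$.} Below, $\mathrm{err}$ denotes a quantity bounded by $C(\sqrt\delta+K\eta)$, where $C$ depends only on $p,\beta,\lambda$. We omit $s$ when it is fixed. Put $d_l=|m_l-m_{l-1}|\le2$. Martingale increments are orthogonal, so $\sum_{l=1}^{K+1}\bE d_l^2\le1$. Also $\sum_{l\ge1}w_l^2\le\beta\delta$. With $d_0:=0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:incr}
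\sum_{l=1}^Kw_l\,\bE(d_{l-1}+d_l+d_{l+1})\le3\sqrt{\beta\delta}.
\end{equation}

For $0\le l\le K$, take two copies of the tilted process that agree up to step $l$ and are conditionally independent afterwards. Mark the second with a prime. Then $\Xi_l=\bE_l\prod_sR_s$. By Lemma \ref{lem:two}(b) and conditional independence, both $\ip{x-m_{l+1}}{x'}$ and $\ip{m_{l+1}}{x'-m_{l+1}'}$ have second moment at most $\eta^2$. For $l=K$ they vanish. Thus
\begin{equation}\label{eq:rep}
\bE\bigl|R-\ip{m_{l+1}}{m_{l+1}'}\bigr|\le2\eta.
\end{equation}
Moreover, $|\ip{m_{l+1}}{m_{l+1}'}-\rho_l|\le d_{l+1}+d_{l+1}'$. With \eqref{eq:incr}, we obtain
\begin{equation}\label{eq:factor}
\sum_{l=1}^Kw_l\,\bE\Bigl|\Xi_l-\prod_s\rho_{s,l}\Bigr|\le\mathrm{err}.
\end{equation}

We next show that $(\rho_l)$ is close to a predictable nondecreasing sequence. Put $y_1=0$ and
\[
y_l:=\max_{1\le j<l}(\rho_j-d_j^2)_+\quad(l\ge2),\qquad e:=\sum_{l=1}^Kw_l|\rho_l-y_l|.
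\]
For $1\le j<l$,
\[
\rho_l\ge2\ip{m_l}{m_{j-1}}-|m_{j-1}|^2=\rho_j-d_j^2+2\ip{m_l-m_j}{m_{j-1}}.
\]
The last inner product has second moment at most $\eta^2$, by Lemma \ref{lem:two}(b) and Jensen's inequality. So $\bE(y_l-\rho_l)_+\le2K\eta$. In the other direction, for $l\ge2$,
\[
\rho_l-y_l\le\rho_l-\rho_{l-1}+d_{l-1}^2\le2d_l+2d_{l-1}.
\]
The term $l=1$ contributes at most $\delta$ to $e$. By \eqref{eq:incr}, $\bE e\le\mathrm{err}$.

Now apply Lemma \ref{lem:rearr} with $\cG_l=\cF_{l-1}$. Its hypothesis holds because $B_{s,j}\ge S_{s,j}\ge0$. Together with \eqref{eq:factor} and $r_1=r_0$, it gives
\begin{equation}\label{eq:high}
\sum_{l=1}^Kw_l(\bE\Xi_l-r_l^p)\ge r_0^{p-1}\sum_s\bE S_{s,1}-\mathrm{err}.
\end{equation}

\paragraph{Controlling the Level $l=0$.} When $\lambda<0$, the weight $w_0$ does not tend to $0$, so this level needs its own argument. Take two copies that agree up to step $0$. Since
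\[
\prod_sR_s\ge\prod_s\min(R_s,r_0)\ge r_0^p-r_0^{p-1}\sum_s(r_0-R_s)_+
\]
and $\bE R_s=\bE\rho_{s,0}$, we have
\begin{equation}\label{eq:zero}
\bE\Xi_0-r_0^p\ge r_0^{p-1}\sum_s\Bigl(\bE\rho_{s,0}-r_0-\bE(R_s-r_0)_+\Bigr).
\end{equation}
Fix $s$. By \eqref{eq:rep} and $\ip{m_1}{m_1'}\le(\rho_1+\rho_1')/2$, we get $\bE(R-r_0)_+\le\bE(\rho_1-r_0)_++2\eta$. The sequence $(\rho_l)$ is a submartingale, and $r_l=r_0$ for $l\le J$. So Lemma \ref{lem:two}(a) gives
\[
W(\rho_1-r_0)\le\bE_1\sum_{l=2}^Jw_l(\rho_l-r_l)=S_2-\bE_1S_{J+1}\le S_2.
\]
As $S_2\ge0$ and $\bE S_2\le S_0+w_0+w_1$, it follows that
\[
\bE(R-r_0)_+\le\frac{S_0+w_0+\delta}W+2\eta.
\]
Insert this into \eqref{eq:zero}, multiply by $w_0$, and add \eqref{eq:high}. Since $S_{s,0}=w_0(\bE\rho_{s,0}-r_0)+\bE S_{s,1}$, the definition of $b$ gives
\[
\sum_{l=0}^Kw_l(\bE\Xi_l-r_l^p)\ge b\sum_sS_{s,0}-\frac{pw_0(w_0+\delta)}W-\mathrm{err}.
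\]
The terms $S_{s,0}$, whose sign we do not know, now cancel in \eqref{eq:deriv}. Uniformly in $\theta$,
\begin{equation}\label{eq:slope}
2\Psi'(\theta)\le\beta-\sum_{l=0}^Kw_lr_l^p-pbc_0+\frac{pw_0(w_0+\delta)}W+\mathrm{err}.
\end{equation}

\paragraph{Controlling $\Psi(0)$.} In this step $\tau=(\tau_1,\dots,\tau_K)$ ranges over $[0,\infty)^K$, and $c\cdot\tau=\sum_{j\ge1}c_j\tau_j$. We claim that
\begin{equation}\label{eq:end}
\limsup_{N\to\infty}\frac{\Psi(0)}p\le\sup_\tau\Bigl\{\phi(b,\tau)-\tfrac12c\cdot\tau\Bigr\}+\epsilon\sum_{j\ge1}c_j.
\end{equation}
At $\theta=0$ the species decouple. So $\Psi(0)/p$ is the corresponding quantity for a single species, and we now let $\Phi_j$ refer to a single species.

Let $\Phi_j^\tau$ be defined by the same recursion with the deterministic variances $\tau_{j+1},\dots,\tau_K$. The first equality in \eqref{eq:lap} also holds for this recursion, and its left side is $2\partial_{\tau_j}\Phi_{j-1}^\tau$. Thus $\Phi_{j-1}^\tau$ is nondecreasing in $\tau_j$. Round each random variance up to the grid $\mathbb T=\{2\epsilon,3\epsilon,\dots\}$. The value $\tau_j$ is obtained with probability at most $e^{-\kappa_j(\tau_j-2\epsilon)}$. Downward induction on $j$ now gives, for $0<\omega\le\zeta_{j+1}$,
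\begin{equation}\label{eq:grid}
e^{\omega\Phi_j(z)}\le\sum_{\tau_{j+1},\dots,\tau_K\in\mathbb T}\exp\Bigl(\omega\Phi_j^\tau(z)-\frac{\omega k}2\sum_{l>j}c_l(\tau_l-2\epsilon)\Bigr).
\end{equation}
For the induction step, take $\omega=\zeta_j$ and average over $Y_j$. Then pass to smaller $\omega$ by the subadditivity of $y\mapsto y^{\omega/\zeta_j}$.

Put $f^\tau=\cT_{\zeta_1,\tau_1}\cdots\cT_{\zeta_K,\tau_K}\ell_\beta$. Enlarging $\Sigma$ to $\{0,1\}^N$ gives
\[
\Phi_0^\tau(z)\le\sum_{i=1}^Nf^\tau(z_i+h)-kh\qquad\text{for every }h.
\]
Uniformly in $\tau$, we have $x_+\le f^\tau(x)\le\ell_{\zeta_1}(x)$. So the minimizers $h$ below, and the minimal values, are bounded uniformly in $\tau$. Since every $c_l$ is positive, the sum over $\tau$ is dominated by a geometric series. For any law $\mu$ with Gaussian tails and $0<\omega\le\zeta_1$, we deduce from \eqref{eq:grid} that
\begin{multline}\label{eq:laplace}
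\limsup_{N\to\infty}\frac1{k\omega}\log\int e^{\omega\Phi_0}d\mu^{\otimes N}\\
\le\sup_\tau\Bigl\{\min_h\Bigl(\frac1{\alpha\omega}\log\int e^{\omega f^\tau(x+h)}\mu(dx)-h\Bigr)-\tfrac12c\cdot\tau\Bigr\}+\epsilon\sum_{j\ge1}c_j.
\end{multline}
The coordinates of $Y_0$ have law $\nu=\cN(-\lambda b/2,b)$. If $\lambda>0$, taking $\mu=\nu$ and $\omega=\lambda$ proves \eqref{eq:end}.

Now let $\lambda<0$. The function $\phi(b,\cdot)$ is bounded, so the supremum in \eqref{eq:end} is attained at some $\hat\tau$. Let $\hat h$ be the minimizer in $\phi(b,\hat\tau)$, and define the probability measure $\mu$ and the function $\phi^\mu$ by
\[
\mu(dx)\propto e^{\lambda f^{\hat\tau}(x+\hat h)}\nu(dx),\qquad
\phi^\mu(\tau)=\min_h\Bigl\{\frac1\alpha\int f^\tau(x+h)\,\mu(dx)-h\Bigr\}.
\]
Since $\lambda<0$ and $f^{\hat\tau}$ is convex, Lemma \ref{lem:concave}(c) applies to $\mu$ and the levels $\zeta_1,\dots,\zeta_{K+1}$. Thus $\phi^\mu$ is concave.

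At $(\hat\tau,\hat h)$, the expressions minimized in $\phi^\mu$ and in $\phi(b,\cdot)$ have the same first derivatives. Hence $\hat h$ is also the minimizer in $\phi^\mu(\hat\tau)$, and $\nabla\phi^\mu(\hat\tau)=\nabla_\tau\phi(b,\hat\tau)$. By concavity, $\hat\tau$ maximizes $\phi^\mu(\tau)-\frac12c\cdot\tau$ over $[0,\infty)^K$. Writing $\mathrm{KL}$ for the relative entropy of $\mu$ with respect to $\nu$, we also have
\[
\phi^\mu(\hat\tau)+\frac{\mathrm{KL}}{\alpha|\lambda|}=\phi(b,\hat\tau).
\]
Two applications of Jensen's inequality give
\[
\frac1{k\lambda}\log\int e^{\lambda\Phi_0}d\nu^{\otimes N}\le\frac1k\int\Phi_0\,d\mu^{\otimes N}+\frac{N\,\mathrm{KL}}{k|\lambda|}\le\frac1{k\omega}\log\int e^{\omega\Phi_0}d\mu^{\otimes N}+\frac{N\,\mathrm{KL}}{k|\lambda|}.
\]
Apply \eqref{eq:laplace} and let $\omega\downarrow0$. The inner minimum there tends to $\phi^\mu(\tau)$ uniformly in $\tau$, because each $f^\tau$ is $1$-Lipschitz. This proves \eqref{eq:end} for $\lambda<0$.

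\paragraph{Conclusion.} By Lemma \ref{lem:concave}(b), $\phi$ lies below its tangent plane at $\tau^*$. So the supremum in \eqref{eq:end} is at most
\[
\phi(\tau^*)+\frac{bc_0}2-\frac12\sum_{j=0}^Kc_j\tau_j^*=\phi(\tau^*)+\frac{bc_0}2-\frac12\sum_{l=0}^Kw_lq_l(1-r_l).
\]
Combine this with \eqref{eq:start} and \eqref{eq:slope}, use $\beta=\lambda+\sum_lw_l$, and let $N\to\infty$ and then $\epsilon\to0$. We get
\[
\limsup_{N\to\infty}\Lambda_N(\lambda)\le p\phi(\tau^*)+\frac\lambda2+\frac12\sum_{l=0}^Kw_l\bigl(1-r_l^p-pq_l(1-r_l)\bigr)+\frac{pw_0(w_0+\delta)}{2W}+C\sqrt\delta.
\]
Young's inequality gives $1-r^p-pq(1-r)\le p\chi(q)$. Also $\zeta=\lambda+\sum_lw_l\mathbf 1_{[q_l,1)}$ and $\chi(0)=1/p$. Hence the second and third terms sum to at most $\frac p2\int_0^1\zeta(t)(1-t^{1/(p-1)})dt$. For every $h$, we have
\[
\phi(\tau^*)\le\frac{f_\zeta(0,h)}\alpha-h+\frac{\log2}{\alpha\beta}.
\]
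As $\delta\to0$, the ratio $w_0(w_0+\delta)/W$ tends to $\lambda^2/\gamma$ if $\lambda<0$, and to $0$ if $\lambda>0$. Letting $\delta\to0$ and then $\beta\to\infty$ completes the proof. \qed

\subsection{Proof of Proposition \ref{prop:lower}}\label{sec:lower}
The first claim is a comparison with one species, in the spirit of \cite{BS}. We have $\prod_sR_s\le\frac1p\sum_sR_s^p$, with equality when $\bs=\bs'$. The kernel $\frac kp\sum_sR_s^p$ is the covariance of $p^{-1/2}\sum_sH_s(\sigma_s,\dots,\sigma_s)$, where the $H_s$ are independent copies of $H$. Slepian's inequality gives $\E M^*\ge\sqrt p\,\E M^*_{\mathrm{pr}}$.

For $\sigma\in\{0,1\}^N$, let $n(\sigma)$ be its number of ones, and let
\[
H^\circ(\sigma)=\bigl(p(\alpha N)^{p-1}\bigr)^{-1/2}\ip{\bA}{\sigma^{\otimes p}}.
\]
Its covariance is $N\xi(\ip\sigma{\sigma'}/N)$ with $\xi(y)=\frac\alpha p(y/\alpha)^p$. This function is convex on $[0,\infty)$, with conjugate $\xi^*(q)=\alpha\frac{p-1}pq^{p/(p-1)}$. Fix $\beta>0$. We use the Parisi formula \cite[Theorem 1.1]{CM}, in the Hopf--Lax form displayed after that theorem. We apply it to scalar spins with law proportional to $\delta_0+e^{\beta h}\delta_1$. In our notation, it states that
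\begin{align*}
\mathsf F(h)&:=\lim_{N\to\infty}\frac1{\beta N}\E\log\sum_{\sigma\in\{0,1\}^N}\exp\Bigl(\beta H^\circ(\sigma)-\frac{\beta^2N}2\xi\Bigl(\frac{n(\sigma)}N\Bigr)+\beta h\,n(\sigma)\Bigr)\\
&=\inf\Bigl\{F_\tau\Bigl(h-\frac12\sum_lw_lq_l\Bigr)+\frac12\sum_lw_l\xi^*(q_l)\Bigr\}.
\end{align*}
The infimum is over $K$, levels $0=\zeta_0<\cdots<\zeta_{K+1}=\beta$, and $\tau\in[0,\infty)^{K+1}$. The shift of $h$ arises because \cite{CM} subtracts $\beta q_K/2$ from the field, while our operators subtract $\frac12\sum_j\zeta_j\tau_j=\frac12(\beta q_K-\sum_lw_lq_l)$.

The one-spin version of \eqref{eq:hess} gives $F_\tau''\le\beta/4$. So $\mathsf F$ is semiconcave. It is also convex, hence differentiable. Since $\mathsf F(h)\ge h_+-C$, there is an $h$ with $\mathsf F'(h)=\alpha$.

By Gaussian concentration, the limit defining $\mathsf F(h)$ is unchanged if we keep only the slice $\{n(\sigma)=j_N\}$ with the largest expected contribution. Any limit point $a$ of $j_N/N$ then satisfies $\mathsf F(h')\ge\mathsf F(h)+a(h'-h)$ for all $h'$. Thus $j_N/N\to\alpha$, and
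\[
\lim_{N\to\infty}\frac1{\beta N}\E\log\sum_{n(\sigma)=j_N}e^{\beta H^\circ(\sigma)}=\mathsf F(h)-\alpha h+\frac{\alpha\beta}{2p}\ge\alpha\inf\Bigl\{\phi(\tau)+\frac12\sum_lw_l\chi(q_l)\Bigr\}.
\]
By Lemma \ref{lem:concave}(a), $\phi$ is nondecreasing in each $q_l$. So replacing every $q_l$ by $\min(q_l,1)$ increases neither term. When $q_K\le1$, put $\zeta=\sum_lw_l\mathbf 1_{[q_l,1)}$. Since $\cT_{\beta,1-q_K}\ell_\beta=\ell_\beta\ge x_+$, we have $F_\tau\ge f_\zeta(0,\cdot)$. The last infimum is therefore at least $\min\cP=\sP/p$. Hence
\[
\liminf_{N\to\infty}\frac1N\E\max_{n(\sigma)=j_N}H^\circ(\sigma)\ge\frac{\alpha\sP}p-\frac{\log2}\beta.
\]
Map each such $\sigma$ into $\Sigma$ by changing $|j_N-k|=o(N)$ coordinates according to a fixed rule. The change in $H^\circ$ is a centered Gaussian with variance $o(N)$. Its expected maximum over at most $2^N$ choices is $o(N)$. So the same bound holds for $\E\max_\Sigma H^\circ=(p(\alpha N)^{p-1})^{-1/2}k^p\,\E M^*_{\mathrm{pr}}$. Letting $\beta\to\infty$ proves the second claim. \qed

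\subsection{Proof of Theorem \ref{thm:all}}\label{sec:all}
Now write $\alpha=k/N$ and $L=\log\binom Nk\to\infty$. The process $X(\bs)=H(\bs)/\sqrt k-k^{p/2}\bar A$ has covariance $\prod_sR_s-\alpha^p$, and $\max X=k^{p/2}(M^*-\bar A)$. Hence
\begin{equation}\label{eq:D}
\Var(\max X)\le1-\alpha^p,\qquad D_N:=\frac{\E\max X}{\sqrt{2pL(1-\alpha^p)}}\le1.
\end{equation}
We first show that $D_N\to1$ in two cases.

\paragraph{Case 1: $\alpha(1-\alpha)\to0$.} Let $n=\min(k,N-k)$, so that $L\sim n\log(N/n)$. Fix $n$ disjoint blocks of size $\lfloor N/n\rfloor$ in $[N]$. Require each $I_s$, or its complement if $k>N/2$, to consist of one point from each block. Suppose two such configurations differ in a fraction $d$ of their $pn$ choices. The AM--GM inequality, concavity in $d$, and $1-n/k\le\alpha$ give
\[
1-\prod_sR_s\ge1-\Bigl(1-\frac{nd}k\Bigr)^p\ge d\Bigl(1-\Bigl(1-\frac nk\Bigr)^p\Bigr)\ge d(1-\alpha^p).
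\]
Attach an independent $\cN(0,(1-\alpha^p)/(pn))$ weight to each element of $[p]\times[N]$, and compare $X$ with the sum of the $pn$ chosen weights. The Sudakov--Fernique inequality gives
\[
\E\max X\ge(1-o(1))\sqrt{2pn(1-\alpha^p)\log(N/n)},
\]
uniformly in $p$. Thus $D_N\to1$.

\paragraph{Case 2: $p\to\infty$ and $\alpha$ has a limit in $(0,1)$.} Given $\epsilon>0$, choose $\delta>0$ such that $\sum_{j\le\delta k}\binom kj\binom{N-k}j\le e^{\epsilon L}$ for large $N$. A greedy choice gives at least $e^{(1-\epsilon)L}$ sets of size $k$ with pairwise intersections at most $(1-\delta)k$. Restrict each $I_s$ to this family. If two configurations differ in a fraction $d$ of the $p$ modes, then
\[
1-\prod_sR_s\ge1-(1-\delta)^{pd}\ge d\bigl(1-(1-\delta)^p\bigr).
\]
The same comparison, with one weight for each mode and each set, gives $\liminf D_N\ge\sqrt{1-\epsilon}$. Thus $D_N\to1$.

\paragraph{Conclusion.} For fixed $p$ and $k/N\to a\in(0,1)$, Theorem \ref{thm:value} gives $D_N\to\varrho_p(a)/\sqrt{1-a^p}$. By \eqref{eq:D}, this ratio is at most $1$. By the two cases and a diagonal argument, it tends to $1$ whenever $p\to\infty$ or $a(1-a)\to0$.

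Every sequence of parameters has a subsequence that falls in Case 1 or Case 2, or along which $p$ is constant and $\alpha$ converges in $(0,1)$. In each situation, $D_N$ and $\varrho_p(\alpha)/\sqrt{1-\alpha^p}$ have the same positive limit. In the last one, this uses Lemma \ref{lem:exist}. The variance bound in \eqref{eq:D} then gives the convergence in $L^2$.

Finally, $\bar A/\Emax$ has variance $\alpha^p/(2pL)\to0$. So $M^*/\Emax\to1$ in probability exactly when $\varrho_p(\alpha)\to1$. This forces $\alpha^p\to0$, because $\varrho_p(\alpha)\le\sqrt{1-\alpha^p}$. Conversely, if $\alpha^p\to0$, every subsequence has a further subsequence along which $p\to\infty$ or $\alpha\to0$. Hence $\varrho_p(\alpha)\to1$. \qed

\end{document}
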